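\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}

\title{Frobenius Stability Is a Commensurability Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Frobenius stability asks that every approximate unitary representation of a group, with errors measured in the Frobenius norm, lie near a true one. We show that for finitely generated groups this property passes both ways between a group and its finite-index subgroups, and that it always holds with a linear rate. We deduce that 3-manifold groups, Coxeter groups, Artin groups, limit groups and free-by-cyclic groups are Frobenius stable only when they are virtually free. These results hold in every unnormalized Schatten $p$-norm with $1<p<\infty$. We also show that stability depends on $p$: cocompact lattices in $F_4^{(-20)}$ are stable for $p=2$ but not for $22<p<\infty$.
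\end{abstract}

\section{Introduction}

Write $\|M\|_p=(\Tr|M|^p)^{1/p}$ for the unnormalized Schatten norm and $\|M\|=\|M\|_\infty$ for the operator norm. Maps $\rho_n:\Gamma\to U(k_n)$ form a {\em $p$-asymptotic representation} of a group $\Gamma$ if $\|\rho_n(xy)-\rho_n(x)\rho_n(y)\|_p\to0$ for all $x,y\in\Gamma$. The group is {\em $p$-stable} if for each such sequence there are representations $\pi_n:\Gamma\to U(k_n)$ with $\|\pi_n(x)-\rho_n(x)\|_p\to0$ for all $x$. The case $p=2$ is the {\em Frobenius stability} of De Chiffre, Glebsky, Lubotzky, and Thom~\cite{DGLT}. Our main result settles how these properties behave under passage to finite index.

\begin{thm}\label{comm}
Let $\Gamma$ be finitely generated, let $\Lambda\le\Gamma$ have finite index, and let $1<p<\infty$. Then $\Gamma$ is $p$-stable if and only if $\Lambda$ is.
\end{thm}

The proof closes Section~3. The statement is false for $p=\infty$, since the Klein bottle group is stable in the operator norm~\cite{ELP} and $\Z^2$ is not~\cite{Voi}. On the way we prove that a finitely generated $p$-stable group is always stable with a linear rate (Theorem~\ref{linear}). We give two applications.

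\begin{thm}\label{class}
Let $1<p<\infty$ and let $\Gamma$ be a finitely generated 3-manifold group, Coxeter group, Artin group or limit group, or a group $F_k\rtimes\Z$ with $F_k$ free of finite rank. Then $\Gamma$ is $p$-stable if and only if it is virtually free.
\end{thm}

\begin{thm}\label{depend}
Let $\Gamma$ be a residually finite, non-elementary hyperbolic group whose first $\ell^2$-Betti number vanishes. Then $\Gamma$ fails to be $p$-stable for all sufficiently large finite $p$. A cocompact lattice in $F_4^{(-20)}$ is Frobenius stable, but it is not $p$-stable for any $22<p<\infty$.
\end{thm}

Positive results on $p$-stability have come from the vanishing of cohomology. This method was introduced in~\cite{DGLT}, extended to other exponents by Lubotzky and Oppenheim~\cite{LO}, and applied to many lattices by Bader, Lubotzky, Sauer, and Weinberger~\cite{BLSW}. The last paper also shows that Frobenius stability does not imply stability in the operator norm. The difficulty of comparing stability in two different norms is pointed out in~\cite{BDL}. To our knowledge Theorem~\ref{depend} gives the first group that is stable for one finite exponent and not for another.

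The negative results closest to ours are due to Glebe. In~\cite{Glebe} he showed that a finitely generated nilpotent group is $p$-stable, for $p>1$, only if it is virtually cyclic. His tool is a {\em skinny} cohomology class, meaning a 2-class that vanishes on the kernel of a homomorphism to $\Z$. In~\cite{Glebe2} he treated groups with a non-torsion cup product of two 1-classes. These criteria need 2-cohomology of the group itself, so they say nothing about rational homology 3-spheres or Coxeter groups. Theorem~\ref{comm} allows the class to live on a finite cover. For weaker forms of operator norm stability, which do hold for many groups in Theorem~\ref{class}, see~\cite{Willett,FFW}.

Our main argument parallels the dimension count in~\cite{Glebe}. An error of size $1/N$ in each of $N$ dimensions has $p$-norm $N^{\frac1p-1}$, which tends to zero when $p>1$. There this count is used to build almost representations that cannot be corrected. We use a similar count to correct them. Taking $N$ copies of an almost representation multiplies its defect by $N^{1/p}$. If the larger almost representation lies within a bounded distance of a true one, then averaging the true one over the copies gives a new almost representation of the original dimension. For $p\le2$ its defect is $O(1/N)$, so the defect has improved by the factor $N^{\frac1p-1}$. For $p>2$ the factor is $N^{-1/p}$. We then repeat the step. Iterating a step that reduces the defect is a standard device~\cite{Kazhdan,DGLT}, and so is inducing an almost representation~\cite{BOT}.

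Section~2 collects the results that we quote. Section~3 contains the averaging argument and the proof of Theorem~\ref{comm}. In Section~4 we extend the formula of~\cite{Glebe} to every finitely generated group with a skinny class, find such classes in finite covers, and prove Theorem~\ref{class}. In Section~5 we build almost representations from $\ell^p$-cocycles and prove Theorem~\ref{depend}.

\section{Background Information}

\subsection{Notation}
From now on $1<p<\infty$. We put $[x,y]=xyx^{-1}y^{-1}$ and $\zeta_n=\exp(2\pi i/n)$, and $b_1$ denotes the first rational Betti number. Schatten norms are also applied to operators from $\C^n$ to an arbitrary Hilbert space. They decrease as the exponent grows, and they satisfy $\|X\|_{2p}^2=\|X^*X\|_p$ and $\|X^*Y\|_p\le\|X\|_{2p}\|Y\|_{2p}$.

Fix a finite generating set $S$ of $\Gamma$. A {\em relator} is any word in $S^{\pm1}$ that represents the identity $e$, and $|w|$ is the length of a word $w$. A {\em tuple} is an element $\varphi\in U(n)^S$, which we evaluate on words. For a finite set $R$ of relators put
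$$\df_R(\varphi)=\max_{r\in R}\|\varphi(r)-1\|_p,\qquad \dist(\varphi,\psi)=\max_{s\in S}\|\varphi(s)-\psi(s)\|_p.$$

Restricting a $p$-asymptotic representation $\rho_n$ to $S$ gives tuples $\varphi_n$ with $\|\varphi_n(w)-\rho_n(g)\|_p\to0$ whenever the word $w$ represents $g$. Conversely, suppose that tuples satisfy $\|\varphi_n(r)-1\|_p\to0$ for every relator $r$. They extend to a $p$-asymptotic representation once a word is chosen for each element of $\Gamma$.

\subsection{The Winding Number Argument}
The next lemma goes back to Kazhdan~\cite{Kazhdan} and to Exel and Loring~\cite{EL}.

\begin{lemma}\label{wind}
Let $x_1,\dots,x_{2g}\in U(n)$ satisfy $\prod_{i=1}^g[x_{2i-1},x_{2i}]=\zeta_n^k\cdot1$, where $0<|k|<n/6$. If $y_1,\dots,y_{2g}\in U(n)$ satisfy $\prod_{i=1}^g[y_{2i-1},y_{2i}]=1$, then $\|x_i-y_i\|\ge\frac1{4g}$ for some $i$.
\end{lemma}
\begin{proof}
Suppose not. Join $x_i$ to $y_i$ by the path $x_i\exp(t\log(x_i^{-1}y_i))$, which stays at distance less than $\frac1{4g}$ from $x_i$. The product of commutators $P(t)$ along these paths has determinant 1, and $\|P(t)-1\|<2$. Hence $\frac1{2\pi i}\Tr\log P(t)$ is continuous and takes integer values. It equals $k$ at $t=0$ and $0$ at $t=1$, a contradiction.
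\end{proof}

\subsection{Special Groups}
We call a group {\em virtually special} if a finite-index subgroup embeds in a finitely generated right-angled Artin group. A hyperbolic group is {\em cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{thm}\label{special}
\leavevmode
\begin{enumerate}
\item Let $x$ be an element of infinite order in a virtually special group. There are a finite-index subgroup $\Lambda$ and a homomorphism $\Lambda\to\Z$ that is nonzero on $\Lambda\cap\langle x\rangle$.
\item Every quasiconvex subgroup of a cubulated hyperbolic group $\Gamma$ has a finite-index subgroup that is a retract of a finite-index subgroup of $\Gamma$.
\item Let $M$ be a compact orientable irreducible 3-manifold with infinite fundamental group and incompressible, possibly empty, boundary. If $M$ is not a closed graph manifold, then $\pi_1M$ is virtually special. If $\pi_1M$ does not contain $\Z^2$, then it is hyperbolic and cubulated, and it contains a quasiconvex closed surface group.
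\item Finitely generated Coxeter groups are virtually special. Those that do not contain $\Z^2$ are hyperbolic and cubulated.
\end{enumerate}
\end{thm}

Part (1) is immediate from Agol's theorem that these groups are virtually RFRS~\cite{Agol08}. Part (2) is due to Agol~\cite{Agol13} and to Haglund and Wise~\cite{HW08}. In (3), Seifert manifolds and torus bundles count as graph manifolds. That statement combines geometrization with \cite{Agol13,Wise,PW1,PW2}; see~\cite{AFW}. The surface is a boundary component, or comes from~\cite{KM} when $M$ is closed. For (4) see \cite{HW10,NR} and Moussong's theorem in~\cite{Davis}.

\subsection{$\ell^p$-Cohomology}\label{lp}
Let $G$ be $\Gamma$ or a finite quotient of $\Gamma$. Its Cayley graph has an edge $(x,s)$ from $x$ to $xs$ for each $x\in G$ and $s\in S$. For $c:G\times S\to\R$ and a word $w$, let $c(x,w)$ be the signed sum of $c$ along the path that starts at $x$ and reads $w$.

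We call $c$ {\em closed} if $c(x,r)=0$ for all $x\in G$ and all relators $r$ of $\Gamma$. The finitely supported function on $G\times S$ that represents the functional $c\mapsto c(x,r)$ is called a {\em loop}. Thus the closed functions are those orthogonal to all loops. For a finite set $R$ of relators, $d_Rc$ is the function $(x,r)\mapsto c(x,r)$ on $G\times R$.

The {\em differential} of $f:\Gamma\to\R$ is $df(x,s)=f(xs)-f(x)$. The reduced cohomology $\bar H^1(\Gamma,\ell^p)$ is the space of closed functions in $\ell^p(\Gamma\times S)$, modulo the closure of the differentials of finitely supported functions. It vanishes for $p=2$ exactly when the first $\ell^2$-Betti number does.

\begin{thm}[\cite{BP,Pansu}]\label{pansu}
If $\Gamma$ is a non-elementary hyperbolic group, then $\bar H^1(\Gamma,\ell^p)\ne0$ for all large $p$. For a cocompact lattice in $F_4^{(-20)}$ this holds for all $p>22$.
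\end{thm}

\subsection{$p$-Stability Results}

\begin{lemma}\label{retract}
Finitely generated free groups are $p$-stable, and so are retracts of $p$-stable groups.
\end{lemma}
\begin{proof}
For a free group, extend the restriction of $\rho_n$ to a basis to a representation. For a retract, compose $\rho_n$ with the retraction, perturb to representations, and restrict them.
\end{proof}

\begin{thm}\label{F4}
A cocompact lattice $\Gamma$ in $F_4^{(-20)}$ satisfies $H^1(\Gamma,V)=H^2(\Gamma,V)=0$ for every unitary representation $V$. It is therefore Frobenius stable.
\end{thm}

The vanishing is a case of the higher property (T) of Bader and Sauer~\cite{BS}. It rests on the fact that no irreducible unitary representation of $F_4^{(-20)}$ has continuous cohomology in degrees 1, 2 or 3~\cite{VZ}. The last sentence is \cite[Theorem 1.2]{DGLT}, which applies to any finitely presented group whose unitary 2-cohomology vanishes.

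\section{Averaging Over Many Copies}

The first lemma says that the defect of a compression is quadratic in the failure of invariance.

\begin{lemma}\label{compress}
Let $\varphi\in U(n)^S$, let $\pi$ be a unitary representation of $\Gamma$ on a Hilbert space $H$, and let $V:\C^n\to H$ be an isometry. Suppose that $\|\pi(s)V-V\varphi(s)\|_{2p}\le\kappa$ for all $s\in S$. Then there is $\psi\in U(n)^S$ such that
$$\|\psi(s)-V^*\pi(s)V\|_p\le\kappa^2\quad\text{and}\quad\|\psi(r)-1\|_p\le|r|^2\kappa^2$$
for all $s\in S$ and all relators $r$.
\end{lemma}
\begin{proof}
For a word $w$ put $T(w)=V^*\pi(w)V$ and $X(w)=(1-VV^*)\pi(w)V$. The hypothesis also holds for $s^{-1}$, so telescoping gives $\|\pi(w)V-V\varphi(w)\|_{2p}\le|w|\kappa$. Multiplying by $1-VV^*$ gives $\|X(w)\|_{2p}\le|w|\kappa$. Since $T(vw)-T(v)T(w)=X(v^{-1})^*X(w)$, we obtain
\begin{equation}\label{quad}
\|T(vw)-T(v)T(w)\|_p\le|v||w|\kappa^2.
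\end{equation}

Write $T(s)=\psi(s)|T(s)|$ with $\psi(s)$ unitary. As $T(s)$ is a contraction and $T(s)^*=T(s^{-1})$,
$$\|\psi(s)-T(s)\|_p=\|1-|T(s)|\|_p\le\|1-T(s^{-1})T(s)\|_p\le\kappa^2.$$
Taking adjoints gives the same bound for $s^{-1}$.

Let $r$ be a relator of length $l$, so that $T(r)=1$. By \eqref{quad}, the product of the values of $T$ on the letters of $r$ is within $\frac12l(l-1)\kappa^2$ of $T(r)$. That product is also within $l\kappa^2$ of $\psi(r)$. The sum of these bounds is at most $l^2\kappa^2$.
\end{proof}

Put $p_0=\max(1,p/2)$. Then $p_0<p\le2p_0$, and the strict inequality is where $p>1$ is used.

\begin{lemma}\label{average}
Let $\varphi\in U(n)^S$, let $\pi$ be a unitary representation of $\Gamma$ on $H$, and let $W:\C^n\otimes\C^N\to H$ be an isometry. Suppose that $\|\pi(s)W-W(\varphi(s)\otimes1)\|_p\le\eta$ for all $s\in S$. Then there is $\psi\in U(n)^S$ such that
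$$\dist(\varphi,\psi)\le\eta N^{-1/p}+\eta^2N^{-1/p_0}\quad\text{and}\quad\|\psi(r)-1\|_p\le|r|^2\eta^2N^{-1/p_0}$$
for all relators $r$.
\end{lemma}
\begin{proof}
Let $J_jv=v\otimes e_j$, and let $\tau(Y)=\frac1N\sum_jJ_j^*YJ_j$ be the average of the diagonal blocks of an operator $Y$ on $\C^n\otimes\C^N$. Passing to the block diagonal does not increase Schatten norms. Hence for $q\ge1$,
\begin{equation}\label{ptrace}
\|\tau(Y)\|_q\le N^{-1/q}\Big(\sum_j\|J_j^*YJ_j\|_q^q\Big)^{1/q}\le N^{-1/q}\|Y\|_q.
\end{equation}

Define an isometry $V:\C^n\to H\otimes\C^N$ by $Vv=N^{-1/2}\sum_jWJ_jv\otimes e_j$, and put
$$E_s=\pi(s)W-W(\varphi(s)\otimes1),\qquad D_s=(\pi(s)\otimes1)V-V\varphi(s).$$
Then $D_sv=N^{-1/2}\sum_jE_sJ_jv\otimes e_j$. It follows that $V^*D_s=\tau(W^*E_s)$ and $D_s^*D_s=\tau(E_s^*E_s)$. By \eqref{ptrace},
\begin{align*}
\|V^*(\pi(s)\otimes1)V-\varphi(s)\|_p&=\|\tau(W^*E_s)\|_p\le\eta N^{-1/p},\\
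\|D_s\|_{2p}^2&\le\|\tau(E_s^*E_s)\|_{p_0}\le N^{-1/p_0}\|E_s\|_{2p_0}^2\le\eta^2N^{-1/p_0}.
\end{align*}
Now apply Lemma~\ref{compress} to $\pi\otimes1$ and $V$.
\end{proof}

\begin{thm}\label{linear}
For a finitely generated group $\Gamma$ and $1<p<\infty$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is $p$-stable.
\item For every $p$-asymptotic representation $\rho_n:\Gamma\to U(k_n)$ there are unitary representations $\pi_n$ on Hilbert spaces $H_n$ and isometries $V_n:\C^{k_n}\to H_n$ such that $\sup_n\|\pi_n(g)V_n-V_n\rho_n(g)\|_p<\infty$ for each $g\in\Gamma$.
\item There are a finite set $R$ of relators and constants $C,\delta_0>0$ with the following property. For every $n$ and every $\varphi\in U(n)^S$ with $\df_R(\varphi)\le\delta_0$, there is a representation $\pi:\Gamma\to U(n)$ with $\dist(\varphi,\pi)\le C\df_R(\varphi)$.
\end{enumerate}
\end{thm}
\begin{proof}
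The implications (3)$\Longrightarrow$(1)$\Longrightarrow$(2) are clear. Assume (2).

We first claim that there are a finite set $R$ of relators and constants $\varepsilon,\eta>0$ such that every tuple $\varphi$ with $\df_R(\varphi)\le\varepsilon$ admits a representation $\pi$ and an isometry $W$ with
$$\max_{s\in S}\|\pi(s)W-W\varphi(s)\|_p\le\eta.$$
If not, let $R_k$ increase to the set of all relators and choose a counterexample for $R_k$, $\varepsilon=1/k$ and $\eta=k$. These tuples extend to a $p$-asymptotic representation that violates (2).

Next suppose that $\df_R(\varphi)=0$. The claim then applies to $\varphi\otimes1_N$ for every $N$. For any relator $r$, telescoping gives $N^{1/p}\|\varphi(r)-1\|_p\le|r|\eta$. Letting $N\to\infty$ shows that $\varphi$ is a representation of $\Gamma$.

Now suppose that $0<\delta=\df_R(\varphi)\le\varepsilon$, and let $N=\lfloor(\varepsilon/\delta)^p\rfloor$. Then $\df_R(\varphi\otimes1_N)=N^{1/p}\delta\le\varepsilon$ and $N^{-1/p}\le2\delta/\varepsilon$. Let $l\ge1$ bound the lengths of the words in $R$. The claim and Lemma~\ref{average} give a tuple $\psi$, of the same dimension as $\varphi$, with
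$$\df_R(\psi)\le l^2\eta^2(2\delta/\varepsilon)^{p/p_0},\qquad\dist(\varphi,\psi)\le2\eta\delta/\varepsilon+\eta^2(2\delta/\varepsilon)^{p/p_0}.$$
Since $p/p_0>1$, there is $\delta_0\in(0,\varepsilon]$, independent of the dimension, such that for $\delta\le\delta_0$ these bounds imply
$$\df_R(\psi)\le\delta/2,\qquad\dist(\varphi,\psi)\le(2\eta/\varepsilon+1)\delta.$$

Repeat this step, stopping if the defect becomes zero. The tuples converge to a tuple $\pi$ with $\df_R(\pi)=0$ and $\dist(\varphi,\pi)\le2(2\eta/\varepsilon+1)\delta$. We have already seen that such a $\pi$ is a representation of $\Gamma$.
\end{proof}

We can now prove Theorem~\ref{comm}.

\begin{proof}
Both groups are finitely generated. Choose a set $T\ni e$ of representatives for $\Gamma/\Lambda$. For $g\in\Gamma$ and $t\in T$ write $gt=(g\cdot t)c(g,t)$ with $g\cdot t\in T$ and $c(g,t)\in\Lambda$. Then $c(gh,t)=c(g,h\cdot t)c(h,t)$. For any map $\rho:\Lambda\to U(k)$ define unitaries on $\ell^2(T)\otimes\C^k$ by
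$$\Ind\rho(g)(\delta_t\otimes v)=\delta_{g\cdot t}\otimes\rho(c(g,t))v.$$
This takes representations to representations. As $T$ is finite, it also takes $p$-asymptotic representations to $p$-asymptotic representations.

Suppose that $\Gamma$ is $p$-stable, and let $\rho_n$ be a $p$-asymptotic representation of $\Lambda$. Perturb $\Ind\rho_n$ to representations $\pi_n$ of $\Gamma$. The isometry $V_nv=\delta_e\otimes v$ satisfies $\Ind\rho_n(g)V_n=V_n\rho_n(g)$ for $g\in\Lambda$. Thus $\|\pi_n(g)V_n-V_n\rho_n(g)\|_p\to0$ for $g\in\Lambda$, and $\Lambda$ satisfies (2) of Theorem~\ref{linear}.

Suppose that $\Lambda$ is $p$-stable, and let $\rho_n$ be a $p$-asymptotic representation of $\Gamma$. Perturb $\rho_n|_\Lambda$ to representations $\pi_n$ of $\Lambda$, and define isometries
$$V_nv=|T|^{-1/2}\sum_{t\in T}\delta_t\otimes\rho_n(t^{-1})v.$$
The component of $\Ind\pi_n(g)V_n-V_n\rho_n(g)$ at $g\cdot t$ is
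$$|T|^{-1/2}\big(\pi_n(c(g,t))\rho_n(t^{-1})-\rho_n((g\cdot t)^{-1})\rho_n(g)\big).$$
It tends to zero in $p$-norm because $c(g,t)t^{-1}=(g\cdot t)^{-1}g$. Hence $\Gamma$ satisfies (2) of Theorem~\ref{linear}.
\end{proof}

\begin{rmk}
By (3), a finitely generated $p$-stable group $\Gamma$ has the same finite quotients as the finitely presented group $\langle S\mid R\rangle$. If $\Gamma$ is residually finite, it is the largest residually finite quotient of that group. So there are only countably many finitely generated, residually finite, $p$-stable groups. For permutation stability there are uncountably many~\cite{LL}.
\end{rmk}

\section{Skinny Cohomology Classes in Finite Covers}

The following is the rational form of the definition in~\cite{Glebe}.

\begin{defn}
A group $\Lambda$ {\em has a skinny class} if there is a surjection $\alpha:\Lambda\to\Z$ such that some nonzero element of $H^2(\Lambda;\Q)$ restricts to zero on $\ker\alpha$.
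\end{defn}

Let $\Lambda$ be finitely generated and let $\alpha:\Lambda\to\Z$ be onto. Put $K=\ker\alpha$, choose $t$ with $\alpha(t)=1$, and let $\theta(k)=t^{-1}kt$ for $k\in K$. The abelianization $K^{ab}$ is a finitely generated $\Z[\theta^{\pm1}]$-module. Put $A=K^{ab}\otimes\Q$. The Wang sequence
$$H_2(K;\Q)\longrightarrow H_2(\Lambda;\Q)\longrightarrow A\xrightarrow{\ \theta-1\ }A$$
is exact. Dualizing, we see that a skinny class exists for $\alpha$ if and only if $\theta$ fixes a nonzero vector of $A$.

The matrices in the next proof are those of~\cite{Glebe}. The only new point is that the phases can be made polynomial without assuming that $\Lambda$ is nilpotent.

\begin{prop}\label{skinny}
A finitely generated group with a skinny class is not $p$-stable.
\end{prop}
\begin{proof}
Keep the notation above. After multiplying a nonzero fixed vector by a suitable integer, we may represent it by $z\in K$ with $\theta(z)z^{-1}\in[K,K]$.

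The module $A$ is finitely generated over the principal ideal domain $\Q[\theta^{\pm1}]$. Its $(\theta-1)$-primary part $A_1$ is therefore a direct summand, annihilated by some $(\theta-1)^m$, and it contains the class of $z$. Choose a linear functional $\lambda$ on $A$ that factors through the projection to $A_1$ and has $\lambda(z)\ne0$. The image of $K$ in $A_1$ is finitely generated over $\Z[\theta^{\pm1}]/(\theta-1)^m$, hence over $\Z$. So we may rescale $\lambda$ to take integer values on $K$.

For $k\in K$ and $j\in\Z$ define the integer
$$q(k,j)=\sum_{i=0}^{m-1}\binom{j}{i+1}\lambda\big((\theta-1)^ik\big).$$
It is additive in $k$, and $q(k,0)=0$. The binomial theorem gives $q(k,j+1)-q(k,j)=\lambda(\theta^jk)$ for all $j\in\Z$. Consequently
\begin{equation}\label{cocycle}
q(k,j+b)=q(k,b)+q(\theta^bk,j).
\end{equation}

Let $n>m$ be prime. Then $q(k,j)$ mod $n$ depends only on $j$ mod $n$, so we may define unitaries on $\ell^2(\Z/n\Z)$ by
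$$\rho_n(t^ak)\delta_j=\zeta_n^{q(k,j)}\delta_{j+a}.$$
Let $x=t^ak$ and $y=t^bk'$ with $k,k'\in K$. Then $xy=t^{a+b}\theta^b(k)k'$, and \eqref{cocycle} gives $\rho_n(x)\rho_n(y)=\zeta_n^{q(k,b)}\rho_n(xy)$. Hence
$$\|\rho_n(xy)-\rho_n(x)\rho_n(y)\|_p\le2\pi|q(k,b)|n^{\frac1p-1},$$
and the $\rho_n$ form a $p$-asymptotic representation.

By the choice of $z$ there is a relation $[t^{-1},z]\prod_i[u_i,v_i]=e$ with $u_i,v_i\in K$. The matrices $\rho_n(u_i)$ and $\rho_n(v_i)$ are diagonal, so they commute. Since $q(z,j)=j\lambda(z)$, we also have $[\rho_n(t^{-1}),\rho_n(z)]=\zeta_n^{\lambda(z)}\cdot1$. By Lemma~\ref{wind}, for large $n$ the map $\rho_n$ stays a fixed distance from every representation on the finite set $\{t^{-1},z,u_i,v_i\}$. This holds in the operator norm, and hence in the $p$-norm.
\end{proof}

Combining this with Theorem~\ref{comm} gives the criterion that we will use.

\begin{thm}\label{virtual}
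If a finite-index subgroup of a finitely generated group $\Gamma$ has a skinny class, then $\Gamma$ is not $p$-stable.
\end{thm}

\begin{lemma}\label{sources}
Each of the following conditions implies that a finitely generated group $\Gamma$ is not $p$-stable.
\begin{enumerate}
\item A finite-index subgroup $\Lambda$ has classes $\alpha,\beta\in H^1(\Lambda;\Q)$ with $\alpha\smile\beta\ne0$.
\item A finite-index subgroup $\Lambda$ has $b_1(\Lambda)\ge2$ and maps onto $\Z$ with finitely generated kernel.
\item $\Gamma$ is virtually special and contains $\Z^2$.
\item $\Gamma$ is hyperbolic and cubulated, and it contains a quasiconvex closed surface group of genus at least 2.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Rescale $\alpha$ to be a surjection to $\Z$. The class $\alpha\smile\beta$ vanishes on its kernel, so it is skinny.

(2) Here $A$ is finite-dimensional, and the cokernel of $\theta-1$ on $A$ has dimension $b_1(\Lambda)-1>0$. So $\theta-1$ has a kernel.

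(3) Let $Z\cong\Z^2$ be a subgroup of $\Gamma$. By Theorem~\ref{special}(1), some finite-index subgroup has a homomorphism $\alpha$ to $\Z$ that is nonzero on its intersection with $Z$. Choose $y\ne e$ in $Z\cap\ker\alpha$. A second finite-index subgroup has a homomorphism $\beta$ to $\Z$ that is nonzero on a power of $y$. Let $\Lambda$ be the intersection of the two subgroups. Then $\alpha$ and $\beta$ are linearly independent on $\Lambda\cap Z\cong\Z^2$. Thus $\alpha\smile\beta\ne0$, and (1) applies.

(4) By Theorem~\ref{special}(2), a finite-index subgroup retracts onto a closed orientable surface group. Pull back two classes on the surface whose cup product is nonzero, and apply (1).
\end{proof}

Closed graph manifolds need not be virtually special, so we treat them directly.

\begin{lemma}\label{graph}
If $M$ is a closed orientable aspherical graph manifold, then $\pi_1M$ is not $p$-stable.
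\end{lemma}
\begin{proof}
By Theorem~\ref{comm} we may pass to a finite cover. We may therefore assume that $M$ has one of the following forms \cite{KL,AFW}:
\begin{itemize}
\item a torus bundle with monodromy $B\in SL_2(\Z)$;
\item an orientable circle bundle over a closed orientable surface of positive genus;
\item a union of products $\Sigma_v\times S^1$, with each $\Sigma_v$ orientable of positive genus, glued along tori on which the fibers from the two sides are not parallel.
\end{itemize}

\medskip\noindent{\bf Case 1:} $\pi_1M=\Z^2\rtimes_B\Z$. For odd $n$ and $x\in\Z^2$ define the Weyl operator $w(x)\delta_j=\zeta_n^{2x_2j+x_1x_2}\delta_{j+x_1}$ on $\ell^2(\Z/n\Z)$. Then
$$w(x)w(y)=\zeta_n^{\omega(x,y)}w(x+y),\qquad\omega(x,y)=x_2y_1-x_1y_2.$$
The matrices $w(x)$ depend only on $x$ mod $n$, and they form a basis of $M_n(\C)$. As $B$ preserves $\omega$, the map $w(x)\mapsto w(Bx)$ is a $*$-automorphism. It is conjugation by some unitary $U$.

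Put $\rho_n(x,a)=w(x)U^a$. Then $\rho_n(x,a)\rho_n(y,b)$ differs from $\rho_n((x,a)(y,b))$ by the scalar $\zeta_n^{\omega(x,B^ay)}$. The defect is thus $O(n^{\frac1p-1})$. Since $[w(0,1),w(1,0)]=\zeta_n^2\cdot1$, Lemma~\ref{wind} shows that $\rho_n$ cannot be perturbed to representations.

\medskip\noindent{\bf Case 2:} $M$ has the second or third form. A circle bundle is regarded as a single piece. The group of each piece has generators $x_i,y_i$ from the handles of the base, boundary elements $c_j$, and a central fiber $h$. They satisfy
\begin{equation}\label{seifert}
\prod_i[x_i,y_i]=h^d\prod_jc_j
\end{equation}
for some integer $d$. On every piece define $\alpha$ by $\alpha(x_1)=1$ and $\alpha=0$ on the other generators. Define $\beta$ in the same way using $y_1$. Both vanish on all the gluing tori, so they extend to homomorphisms $\pi_1M\to\Z$. Form $K$, $A$ and $\theta$ from $\alpha$.

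Conjugation by $K$ acts trivially on $A$, and $\alpha(x_1)=1$. So conjugation by $x_1$ acts on $A$ as $\theta^{-1}$. Each fiber $h$ lies in $K$ and commutes with the element $x_1$ of its piece, so its class in $A$ is fixed by $\theta$. If one of these classes is nonzero, we have a skinny class.

Otherwise all conjugates of all fibers vanish in $A$. The group of a gluing torus has a finite-index subgroup generated by two such conjugates, so every $c_j$ vanishes in $A$. For $i\ge2$ the commutator $[x_i,y_i]$ lies in $[K,K]$. Thus \eqref{seifert} says that $\theta$ fixes the class of $y_1$ in $A$. This class is nonzero because $\beta(y_1)=1$. Again we have a skinny class, and Proposition~\ref{skinny} applies.
\end{proof}

We turn to the proof of Theorem~\ref{class}.

\begin{proof}
Virtually free groups are $p$-stable by Lemma~\ref{retract} and Theorem~\ref{comm}. Assume that $\Gamma$ is not virtually free.

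\medskip\noindent{\bf 3-manifold groups.} By Scott's core theorem and Theorem~\ref{comm}, we may assume that the manifold is compact and orientable. By the prime decomposition and the loop theorem, $\Gamma$ is a free product of a free group and the groups of compact irreducible manifolds with incompressible boundary; see~\cite{AFW}. One of these manifolds, $M$, has infinite fundamental group, since $\Gamma$ is not virtually free. By Lemma~\ref{retract} it suffices to show that $\pi_1M$ is not $p$-stable. If $M$ is a closed graph manifold, use Lemma~\ref{graph}. Otherwise use Theorem~\ref{special}(3), together with Lemma~\ref{sources}(3) if $\pi_1M$ contains $\Z^2$ and Lemma~\ref{sources}(4) if it does not.

\medskip\noindent{\bf Coxeter groups.} By Theorem~\ref{special}(4) and Lemma~\ref{sources}(3), we may assume that $\Gamma$ is hyperbolic and cubulated. We locate a surface subgroup as in~\cite{GLR}. Join two Coxeter generators when their product has finite order. If this graph were chordal and all its complete subgraphs generated finite groups, then $\Gamma$ would be an iterated amalgam of finite groups over finite groups, hence virtually free. So the graph has either a chordless cycle of length at least 4 or a minimal complete subgraph generating an infinite group.

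The corresponding standard subgroup is the reflection group of a compact polygon or simplex, Euclidean or hyperbolic, of dimension at least 2~\cite{Davis}. It is not Euclidean, as $\Gamma$ contains no $\Z^2$. The stabilizer of the plane spanned by a 2-dimensional face acts cocompactly on that plane, so it contains a quasiconvex closed surface group. Standard subgroups are quasiconvex in $\Gamma$, so Lemma~\ref{sources}(4) applies.

\medskip\noindent{\bf Artin groups.} As $\Gamma$ is not free, two standard generators $s,t$ satisfy a braid relation of some finite length $m\ge2$. The associated Coxeter group is residually finite, so it has a finite quotient $Q$ in which $\bar s\ne\bar t$. Let $Q$ act on $\Z[Q]$ by conjugation.

Sending each standard generator $u$ to $([\bar u],\bar u)$ defines a homomorphism $\Gamma\to\Z[Q]\rtimes Q$. Indeed, either side of a braid relation has as its first coordinate the sum, over the reflections of the corresponding dihedral group, of their images in $Q$. We get a homomorphism from the finite-index subgroup $\Lambda=\ker(\Gamma\to Q)$ to $\Z[Q]$.

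The commuting elements $s^2$ and $(st)^m$ lie in $\Lambda$. Their images are $2[\bar s]$ and $2\sum_r[\bar r]$, where $r$ runs over the reflections of the dihedral group of $s$ and $t$. The second involves $[\bar t\,]$, so the two are linearly independent. Hence $\Lambda$ has two rational 1-classes whose cup product is nonzero on $\langle s^2,(st)^m\rangle\cong\Z^2$. Apply Lemma~\ref{sources}(1).

\medskip\noindent{\bf Limit groups.} A non-free limit group contains a closed orientable surface group of positive genus~\cite{Wilton18}. Every finitely generated subgroup of a limit group is a retract of a finite-index subgroup~\cite{Wilton08}. So Lemma~\ref{sources}(1) applies.

\medskip\noindent{\bf The groups $F_k\rtimes\Z$.} Here $k\ge1$. Every finite-index subgroup maps onto $\Z$ with finitely generated kernel, so by Lemma~\ref{sources}(2) we only need one with $b_1\ge2$. For $k=1$ the group is virtually $\Z^2$. If $k\ge2$ and $\Gamma$ contains $\Z^2$, a finite-index subgroup maps onto a non-abelian free group~\cite{Button}. Otherwise $\Gamma$ is hyperbolic~\cite{Brinkmann} and cubulated~\cite{HagenWise}. The same conclusion then follows from Theorem~\ref{special}(2), applied to a quasiconvex free subgroup of rank two.
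\end{proof}

\section{Construction of Almost Representations from $\ell^p$-Cocycles}

We again use permutation matrices multiplied by phases, but the phases now come from an $\ell^p$-cocycle. The linear rate in Theorem~\ref{linear} lets us differentiate. We use the notation of Section~\ref{lp} and write $p'$ for the conjugate exponent of $p$.

\begin{lemma}\label{pairing}
Let $\Gamma$ be finitely generated and $p$-stable. There are a finite set $R$ of relators and a constant $C_1$ such that
$$|\langle w,c\rangle|\le C_1\|w\|_{p'}\|d_Rc\|_p$$
for every finite quotient $G$ of $\Gamma$, every $c:G\times S\to\R$, and every linear combination $w$ of loops in $G\times S$.
\end{lemma}
\begin{proof}
Take $R$ and $C$ from Theorem~\ref{linear}(3). Define tuples of unitaries on $\ell^2(G)$ by
$$(\varphi_t(s)f)(x)=\exp(itc(x,s))f(xs).$$
Then $\varphi_0$ is a representation of $\Gamma$. For a relator $r$, the matrix $\varphi_t(r)$ is diagonal with entries $\exp(itc(x,r))$. So $\df_R(\varphi_t)\le t\|d_Rc\|_p$ for $t>0$. For small $t$ there are therefore representations $\pi_t$ with $\dist(\varphi_t,\pi_t)\le Ct\|d_Rc\|_p$.

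Along some sequence $t\to0$ the limit $B(g)=\lim t^{-1}(\pi_t(g)\varphi_0(g)^{-1}-1)$ exists for all $g\in S$, and hence for all $g\in\Gamma$. It is skew-adjoint and satisfies
$$B(gh)=B(g)+\varphi_0(g)B(h)\varphi_0(g)^{-1}.$$
Let $ic'(x,g)$ be the diagonal entry of $B(g)$ at $x$. Then $c'(x,gh)=c'(x,g)+c'(xg,h)$, so the restriction of $c'$ to $G\times S$ is closed.

For $s\in S$, the matrix $B(s)$ is within $C\|d_Rc\|_p$ of the diagonal matrix with entries $ic(x,s)$. Passing to the diagonal does not increase the $p$-norm, so $\|c-c'\|_p\le C|S|^{1/p}\|d_Rc\|_p$. Finally $\langle w,c\rangle=\langle w,c-c'\rangle$, and H\"older's inequality completes the proof.
\end{proof}

\begin{thm}\label{ellp}
Let $\Gamma$ be finitely generated and residually finite, and let $2<p<\infty$. If $\bar H^1(\Gamma,\ell^2)=0$ and $\bar H^1(\Gamma,\ell^p)\ne0$, then $\Gamma$ is not $p$-stable.
\end{thm}
\begin{proof}
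Suppose that $\Gamma$ is $p$-stable, and take $R$ and $C_1$ from Lemma~\ref{pairing}. Let $\beta\in\ell^p(\Gamma\times S)$ be closed with nonzero class. By the Hahn--Banach theorem there is $z\in\ell^{p'}(\Gamma\times S)$ with $\langle z,\beta\rangle=1$ and $\langle z,df\rangle=0$ for all finitely supported $f$.

Since $p'<2$, we have $z\in\ell^2$. Since $\bar H^1(\Gamma,\ell^2)=0$, the function $z$ is orthogonal to every closed $\ell^2$-function. Thus $z$ is an $\ell^2$-limit of linear combinations of loops.

Fix $\varepsilon>0$. The operator $d_R$ is bounded on $\ell^p$ and $d_R\beta=0$. Restricting $\beta$ to a large finite set therefore gives a finitely supported $b$ with
$$\langle z,b\rangle>\tfrac12,\qquad\|d_Rb\|_p<\varepsilon.$$
We will scatter translates of $b$ over a finite quotient, with a small density $\mu$ and random signs.

Let $\xi_y$, for $y\in\Gamma$, be independent random variables that take each of the values $\pm1$ with probability $\mu/2$ and are otherwise $0$. For a finitely supported function $a$ on $\Gamma\times I$, where $I$ is $S$ or $R$, define the norms
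$$[a]_q=\Big(\sum_{i\in I}\E\Big|\sum_y\xi_ya(y,i)\Big|^q\Big)^{1/q}.$$
They satisfy
\begin{gather}
[a]_{p'}\le\mu^{1/p'}\|a\|_{p'},\qquad[a]_{p'}\le|I|\,[a]_2=|I|\mu^{1/2}\|a\|_2,\label{low}\\
[a]_p^p\le\mu\|a\|_p^p+O(\mu^2)\quad\text{as $\mu\to0$ with $a$ fixed.}\label{high}
\end{gather}
For the first bound, condition on which $\xi_y$ are nonzero and use
$$\E\Big|\sum\pm a_y\Big|^{p'}\le\Big(\sum a_y^2\Big)^{p'/2}\le\sum|a_y|^{p'}.$$
The second follows from Jensen's inequality. For \eqref{high}, note that only finitely many $\xi_y$ are involved, and two or more of them are nonzero with probability $O(\mu^2)$.

By \eqref{high} we can fix $\mu>0$ so that $[d_Rb]_p\le\mu^{1/p}\varepsilon$. Next choose a linear combination $w$ of loops so close to $z$ in $\ell^2$ that
$$\langle w,b\rangle>\tfrac12,\qquad|S|\mu^{1/2}\|w-z\|_2\le\mu^{1/p'}.$$
Write $w$ as the sum of the restrictions of $z$ and of $w-z$ to the support of $w$. Applying the two bounds in \eqref{low} to these two terms gives $[w]_{p'}\le\mu^{1/p'}(\|z\|_{p'}+1)$.

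Choose a finite quotient $G$ that is injective on the finite set of elements of $\Gamma$ occurring in the supports of $b$, $d_Rb$ and $w$. Now index the independent variables by $G$. For $a$ equal to any of these three functions and $x\in G$, put
$$\hat a(x,i)=\sum_{y\in\Gamma}\xi_{x\bar y^{-1}}\,a(y,i).$$
This is a random linear combination of left translates of the image of $a$ in $G$. Hence $\hat w$ is a linear combination of loops, and $d_R\hat b=\widehat{d_Rb}$. By the choice of $G$ we also have
$$\E\|\hat a\|_q^q=|G|\,[a]_q^q,\qquad\E\langle\hat w,\hat b\rangle=|G|\mu\langle w,b\rangle.$$

Apply Lemma~\ref{pairing} to $\hat w$ and $\hat b$, take expectations, and use H\"older's inequality:
$$\tfrac12|G|\mu\le C_1|G|\,[w]_{p'}\,[d_Rb]_p\le C_1|G|\mu\,(\|z\|_{p'}+1)\,\varepsilon.$$
Neither $C_1$ nor $z$ depends on $\varepsilon$, so this is false for small $\varepsilon$.
\end{proof}

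It remains to prove Theorem~\ref{depend}.

\begin{proof}
The first statement follows from Theorems~\ref{ellp} and~\ref{pansu}. Let $\Gamma$ be a cocompact lattice in $F_4^{(-20)}$. It is finitely generated and linear, so it is residually finite. By Theorem~\ref{F4} it is Frobenius stable and $\bar H^1(\Gamma,\ell^2)=0$. By Theorem~\ref{pansu} we have $\bar H^1(\Gamma,\ell^p)\ne0$ for $p>22$. Theorem~\ref{ellp} shows that $\Gamma$ is not $p$-stable for $22<p<\infty$.
\end{proof}

\begin{rmk}
We do not know whether Theorem~\ref{comm} holds for $p=1$, where averaging gains nothing. Nor do we know the exact set of exponents for which a cocompact lattice in $F_4^{(-20)}$ is stable. Finally, by Lemma~\ref{sources}(4), Theorem~\ref{class} would extend to all cubulated hyperbolic groups if each one that is not virtually free contained a quasiconvex closed surface group.
\end{rmk}

\begin{thebibliography}{99}
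\bibitem{Agol08} I. Agol, Criteria for virtual fibering, {\em J. Topol.} 1 (2008).
\bibitem{Agol13} I. Agol, The virtual Haken conjecture, {\em Doc. Math.} 18 (2013).
\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, {\em 3-Manifold Groups}, EMS, 2015.
\bibitem{BDL} B. Bachner, A. Dogon, A. Lubotzky, On $L^1$-approximation of groups, arXiv:2508.17392.
\bibitem{BLSW} U. Bader, A. Lubotzky, R. Sauer, S. Weinberger, Stability and instability of lattices in semisimple groups, {\em J. Anal. Math.} 151 (2023).
\bibitem{BS} U. Bader, R. Sauer, Higher Kazhdan property and unitary cohomology of arithmetic groups, arXiv:2308.06517.
\bibitem{BP} M. Bourdon, H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, {\em J. Reine Angew. Math.} 558 (2003).
\bibitem{Brinkmann} P. Brinkmann, Hyperbolic automorphisms of free groups, {\em Geom. Funct. Anal.} 10 (2000).
\bibitem{BOT} M. Burger, N. Ozawa, A. Thom, On Ulam stability, {\em Israel J. Math.} 193 (2013).
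\bibitem{Button} J. O. Button, Large groups of deficiency 1, {\em Israel J. Math.} 167 (2008).
\bibitem{Davis} M. Davis, {\em The Geometry and Topology of Coxeter Groups}, Princeton, 2008.
\bibitem{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, Stability, cohomology vanishing, and nonapproximable groups, {\em Forum Math. Sigma} 8 (2020).
\bibitem{ELP} S. Eilers, T. Loring, G. Pedersen, Stability of anticommutation relations: an application of noncommutative CW complexes, {\em J. Reine Angew. Math.} 499 (1998).
\bibitem{EL} R. Exel, T. Loring, Almost commuting unitary matrices, {\em Proc. Amer. Math. Soc.} 106 (1989).
\bibitem{FFW} F. Fournier-Facio, R. Willett, The local lifting property, property FD, and stability of approximate representations, arXiv:2603.18456.
\bibitem{Glebe} F. Glebe, Frobenius non-stability of nilpotent groups, arXiv preprint, 2022.
\bibitem{Glebe2} F. Glebe, A cup product obstruction to Frobenius stability, arXiv preprint.
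\bibitem{GLR} C. Gordon, D. Long, A. Reid, Surface subgroups of Coxeter and Artin groups, {\em J. Pure Appl. Algebra} 189 (2004).
\bibitem{HagenWise} M. Hagen, D. Wise, Cubulating hyperbolic free-by-cyclic groups: the general case, {\em Geom. Funct. Anal.} 25 (2015).
\bibitem{HW08} F. Haglund, D. Wise, Special cube complexes, {\em Geom. Funct. Anal.} 17 (2008).
\bibitem{HW10} F. Haglund, D. Wise, Coxeter groups are virtually special, {\em Adv. Math.} 224 (2010).
\bibitem{KM} J. Kahn, V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, {\em Ann. of Math.} 175 (2012).
\bibitem{KL} M. Kapovich, B. Leeb, 3-manifold groups and nonpositive curvature, {\em Geom. Funct. Anal.} 8 (1998).
\bibitem{Kazhdan} D. Kazhdan, On $\varepsilon$-representations, {\em Israel J. Math.} 43 (1982).
\bibitem{LL} A. Levit, A. Lubotzky, Uncountably many permutation stable groups, {\em Israel J. Math.} 251 (2022).
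\bibitem{LO} A. Lubotzky, I. Oppenheim, Non $p$-norm approximated groups, {\em J. Anal. Math.} 141 (2020).
\bibitem{NR} G. Niblo, L. Reeves, Coxeter groups act on CAT(0) cube complexes, {\em J. Group Theory} 6 (2003).
\bibitem{Pansu} P. Pansu, Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1, {\em Rend. Sem. Mat. Univ. Politec. Torino}, special issue (1989).
\bibitem{PW1} P. Przytycki, D. Wise, Graph manifolds with boundary are virtually special, {\em J. Topol.} 7 (2014).
\bibitem{PW2} P. Przytycki, D. Wise, Mixed 3-manifolds are virtually special, {\em J. Amer. Math. Soc.} 31 (2018).
\bibitem{VZ} D. Vogan, G. Zuckerman, Unitary representations with nonzero cohomology, {\em Compositio Math.} 53 (1984).
\bibitem{Voi} D. Voiculescu, Asymptotically commuting finite rank unitary operators without commuting approximants, {\em Acta Sci. Math. (Szeged)} 45 (1983).
\bibitem{Willett} R. Willett, Conditional representation stability, classification of $*$-homomorphisms, and relative eta invariants, arXiv:2408.13350.
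\bibitem{Wilton08} H. Wilton, Hall's theorem for limit groups, {\em Geom. Funct. Anal.} 18 (2008).
\bibitem{Wilton18} H. Wilton, Essential surfaces in graph pairs, {\em J. Amer. Math. Soc.} 31 (2018).
\bibitem{Wise} D. Wise, {\em The Structure of Groups with a Quasiconvex Hierarchy}, Princeton, 2021.
\end{thebibliography}

\end{document}
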